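\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\n}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\bT}{\mathbf T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
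\DeclareMathOperator{\ind}{ind}

\title[The Steklov counting function on $C^{1,\alpha}$ domains]{The remainder in Weyl's law for Steklov eigenvalues on $C^{1,\alpha}$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the counting function of Steklov eigenvalues obeys Weyl's law with H\"ormander's remainder $O(\sigma^{n-2})$ on every $C^{1,\alpha}$ domain of dimension $n\ge5$ when $\alpha>1/2$, and that this is false when $\alpha<1/2$. The same remainder holds for $\alpha>2/3$ in dimension four and for $\alpha>5/6$ in dimension three. A P\'olya-type inequality with Weyl's constant follows. We also find the optimal exponent of the remainder for every $\alpha$ when $n=2$ or $n\geq 5$, and for $\alpha\le1/2$ when $n=3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded Lipschitz domain in a smooth complete Riemannian manifold $M^n$, $n\ge2$, with outward unit normal $\nu$. The Steklov eigenvalues of $\Omega$ are the numbers $\sigma$ for which the problem
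\[
\begin{cases}\Delta u=0&\text{in }\Omega,\\ \pd_\nu u=\sigma u&\text{on }\pd\Omega\end{cases}
\]
has a nonzero solution. They form a sequence $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots\to\infty$, the spectrum of the Dirichlet-to-Neumann map. We refer to \cite{GP,CGGS} for background.

This paper concerns the counting function $N(\sigma)=\#\{k:\sigma_k<\sigma\}$ and its remainder
\[
R(\sigma)=N(\sigma)-c_{n-1}\Vol(\pd\Omega)\sigma^{n-1},\qquad c_d=\frac{\Vol(\mathbb B^d)}{(2\pi)^d}.
\]
Weyl's law $R(\sigma)=o(\sigma^{n-1})$ is due to Sandgren \cite{Sa} for $C^2$ boundaries, to Agranovich \cite{Ag} for piecewise $C^1$ boundaries, and to Karpukhin, Lagac\'e and Polterovich \cite{KLP} ($n=2$) and Rozenblum \cite{Ro} for Lipschitz boundaries. For a smooth boundary, H\"ormander's theorem \cite{Ho} gives
\begin{equation}\label{sharp}
R(\sigma)=O(\sigma^{n-2}),
\end{equation}
and the ball shows that this order cannot be improved. Girouard, Karpukhin, Levitin and Polterovich \cite{GKLP} proved \eqref{sharp} for $C^{2,\alpha}$ boundaries. They also proved it for $C^{1,1}$ boundaries when $n=2$, and asked how far that hypothesis can be relaxed. Their proof compares $\sigma_k$ with the spectrum of the boundary Laplacian, as in \cite{PS,CGH}, and then uses the sharp Weyl law of Zielinski and Ivrii \cite{Zi,Iv} for nonsmooth coefficients. The comparison needs a bounded second fundamental form, so it is not available below $C^{1,1}$.

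He and Wang \cite{HW} asked for a Steklov analogue of P\'olya's conjecture, that is, an upper bound for $N(\sigma)$ by its Weyl term. On $C^{1,\alpha}$ domains they obtained $N(\sigma)\le C\Vol(\pd\Omega)(\sigma+C')^{n-1}$, with constants depending on the geometry. A shift $C'$ is needed if $C$ is to be Weyl's constant, since $N(\sigma)=\lceil\sigma\rceil^2$ for the unit ball of $\R^3$. With $C=c_{n-1}$ their inequality is equivalent to the upper bound in \eqref{sharp}.

We show that \eqref{sharp} holds for boundaries which need not have a curvature at any point.

\begin{thm}[Main Theorem]\label{thm:main}
Let $\Omega$ be a bounded $C^{1,\alpha}$ domain in $M^n$, $0<\alpha<1$, and let
\begin{equation}\label{kappa}
\kappa=\min\Big\{2\alpha,\ \alpha+\frac{n-2}{3}\min\{\alpha,\tfrac12\}\Big\}.
\end{equation}
Then for every $\epsilon>0$,
\[
N(\sigma)=c_{n-1}\Vol(\pd\Omega)\sigma^{n-1}+O\big(\sigma^{n-2}+\sigma^{n-1-\kappa+\epsilon}\big).
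\]
In particular, \eqref{sharp} holds if $n\ge5$ and $\alpha>1/2$, if $n=4$ and $\alpha>2/3$, and if $n=3$ and $\alpha>5/6$.
\end{thm}

\begin{cor}\label{cor:polya}
In these three cases there is a constant $C$, depending on $\Omega$, such that
\begin{equation}\label{polya}
N(\sigma)\le c_{n-1}\Vol(\pd\Omega)(\sigma+C)^{n-1}\qquad\text{for all }\sigma>0.
\end{equation}
Moreover $\sigma_k=\big(k/(c_{n-1}\Vol(\pd\Omega))\big)^{1/(n-1)}+O(1)$, and the multiplicity of $\sigma_k$ is $O(k^{(n-2)/(n-1)})$.
\end{cor}

The corollary is immediate from \eqref{sharp}. The next theorem limits what can be true.

\begin{thm}\label{thm:examples}
Let $\kappa^*=\alpha$ for $n=2$, $\kappa^*=4\alpha/3$ for $n=3$, and $\kappa^*=2\alpha$ for $n\ge4$. If $\kappa^*<1$, there is a bounded $C^{1,\alpha}$ domain in $\R^n$ with
\[
\limsup_{\sigma\to\infty}\frac{\log|R(\sigma)|}{\log\sigma}\ge n-1-\kappa^*.
\]
If $n\ge3$ and $\alpha<1/2$, there is a bounded $C^{1,\alpha}$ domain in $\R^n$ on which \eqref{polya} fails for every $C$.
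\end{thm}

Thus the exponent in Theorem \ref{thm:main} is optimal for every $\alpha$ when $n=2$ or $n\ge5$, and for $\alpha\le1/2$ when $n=3$. The critical regularity for \eqref{sharp} and \eqref{polya} is $C^{1,1/2}$ when $n\ge5$. When $n=2$, the hypothesis $C^{1,1}$ of \cite{GKLP} cannot be weakened to any $C^{1,\alpha}$. We do not determine the critical exponent for \eqref{sharp} in the two remaining dimensions. It lies in $[3/4,5/6]$ for $n=3$ and in $[1/2,2/3]$ for $n=4$.

Smoothing the boundary at the wavelength $1/\sigma$ may change eigenvalues by a factor $1+O(\sigma^{-\alpha})$. We have to show that this first order change is hardly seen by $N$. A thin layer reduction, of the kind used for the Robin problem in \cite{PP}, replaces the Steklov problem by a second order operator on the boundary. In suitable coordinates the boundary metric is $C^{2\alpha}$; this quadratic gain is the one found by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} for isometric embeddings. The second fundamental form remains as a large oscillating perturbation.

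The main work is to show that this perturbation is small outside a subspace of small dimension. We truncate the coefficients in frequency, as in the work of Tataru and Smith \cite{Ta,Sm}, and count large singular values in the manner of Birman and Schwinger. The required bounds on densities resemble the velocity averaging lemma \cite{GLPS} and the estimates at a Fermi surface in \cite{FLLS}. We prove them by induction on scales, in the spirit of \cite{Gu}, and change the operator by a finite rank term at each step. The Weyl law then comes from a commutator trace identity of the type of Harrell and Stubbe \cite{HS} and Levitin and Parnovski \cite{LP}. No wave parametrix is needed.

Sections \ref{sec:HS} and \ref{sec:count} treat a general class of operators with rough coefficients. Theorem \ref{thm:main} is deduced in Section \ref{sec:domains}, and Theorem \ref{thm:examples} is proved in Section \ref{sec:examples}. Throughout, $d=n-1$.

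\section{Hilbert--Schmidt estimates for operators with rough coefficients}\label{sec:HS}

In this section and the next, $\alpha\ne1/2$, the number $\epsilon>0$ is small and fixed, and $\lambda$ is large. Put
\[
B=\lambda^{1-\alpha},\qquad F=\max\{1,\lambda^{1-2\alpha}\},\qquad \theta_0=(F/\lambda)^{1/3},\qquad w=\max\{1,\lambda^{1-\kappa+\epsilon}\}.
\]
Then
\begin{equation}\label{kappa2}
\lambda^{1-\kappa}=\max\{B^2/\lambda,\ B\theta_0^{(d-1)/2}\},\qquad B^2/\lambda\le F\le w .
\end{equation}
On $\T^d=\R^d/2\pi\Z^d$, let $S_\mu$ be a smooth truncation to the frequencies $|\xi|\le\mu$. For a function $f$ write $f_\mu=(S_\mu-S_{\mu/2})f$.

\begin{assumption}\label{ass}
The real symmetric matrix $a$ and the real function $b$ on $\T^d$ satisfy $|a-I|+|b-1|\le c_*$, where $c_*$ is a small constant. Every coefficient $c\in\{a^{ij},b\}$ satisfies
\[
\|\pd^\beta c\|_\infty\lesssim_\beta\lambda^{|\beta|-\alpha}\quad(|\beta|\ge1),\qquad \|c_\mu\|_\infty\lesssim\mu^{-2\alpha}+\mu^{1-\alpha}/\lambda\quad(\mu\ge1).
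\]
\end{assumption}

Let $\bar c=S_{\lambda\theta_0}c$. One checks that $(\lambda\theta_0)^{1+\alpha}\ge\lambda$ and $(\lambda\theta_0)^{2-\alpha}\le\lambda F$. Therefore
\begin{equation}\label{coef}
|\n\bar c|\lesssim F,\qquad |c-\bar c|\lesssim\lambda^{-\alpha},\qquad \lambda\|c_\mu\|_\infty\lesssim\mu^{1-\alpha}\quad\text{for }\mu\gtrsim\lambda\theta_0 .
\end{equation}
Define
\[
A[a,b]=\lambda^{-1}(-\dv a\n-\lambda^2b),\qquad A=A[a,b],\qquad \bar A=A[\bar a,\bar b].
\]
The symbol of $\bar A$ is $p(x,\xi)=\lambda^{-1}(\bar a\xi\cdot\xi-\lambda^2\bar b)$, and its velocity is $v=\pd_\xi p=2\bar a\xi/\lambda$.

For a self-adjoint operator $H$ and $1\le t\le\lambda$, put
\[
\la H\ra_t=t+\min\{|H|,\lambda\},\qquad \|u\|_{H,t}=\|\la H\ra_t^{1/2}u\|.
\]
The norm, the Hilbert--Schmidt norm and the singular values of an operator $V$ \emph{relative to $(H,t)$} are those of $\la H\ra_t^{-1/2}V\la H\ra_t^{-1/2}$. The \emph{blocks} of $(H,t)$ are the $O(\log\lambda)$ spectral subspaces on which $s\le\la H\ra_t<2s$, with $s$ dyadic. An \emph{annular multiplier} is an operator $m(D/\lambda)$ with a fixed $m\in C_c^\infty(\{1/3<|\xi|<3\})$. Fix a real one, $\chi$, supported in $1/2<|\xi|<2$ and equal to $1$ for $3/4\le|\xi|\le3/2$.

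\begin{thm}\label{thm:HS}
Let $d\ge2$ and let Assumption \ref{ass} hold. There are $\epsilon'>0$, independent of $\lambda$, and a self-adjoint operator
\[
H=\bar A+\chi(A-\bar A)\chi+K+O(1),\qquad \rank K\lesssim\lambda^{-\epsilon'}w\lambda^{d-1},
\]
with the following property. For every coefficient $c$ and all annular multipliers $m_1,m_2$, the squared Hilbert--Schmidt norm of $m_1\,(\pd_kc-\pd_k\bar c)\,m_2$ relative to $(H,w)$ is $O(\lambda^{-\epsilon'}w\lambda^{d-1})$.
\end{thm}

Here $O(1)$ refers to the operator norm on $L^2$. The proof takes up the rest of the section. We begin with a way to pass between the norms $\|\cdot\|_{H,t}$.

\begin{lem}\label{lem:transfer}
(i) Suppose that $H'T=T'H+C$, where $\|T\|,\|T'\|\lesssim1$ and $|\la Cu,u'\ra|\le k\|u\|_{H,t}\|u'\|_{H',t}$. Then
\[
\|Tu\|_{H',t}\lesssim(1+k)(\log\lambda)^2\|u\|_{H,t}.
\]
If $u$ lies in one block of $(H,t)$, it suffices that the identity hold on $u$.

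(ii) If $V$ is symmetric and has norm $o((\log\lambda)^{-2})$ relative to $(H,t)$, then for $t'\ge t$ the norms $\|\cdot\|_{H+V,t'}$ and $\|\cdot\|_{H,t'}$ agree up to a factor $O((\log\lambda)^2)$.
\end{lem}

\begin{proof}
(i) Let $u$ lie in the block $s$ of $H$, and let $\Pi$ project onto the block $s'$ of $H'$. We claim that $\sqrt{s'}\|\Pi Tu\|\lesssim(1+k)\sqrt s\|u\|$. This is trivial for $s'\le4s$. Otherwise $\|Hu\|\lesssim s\|u\|$ and $|H'|\gtrsim s'$ on the range of $\Pi$. The identity then gives $s'\|\Pi Tu\|\lesssim(s+k\sqrt{ss'})\|u\|$, which proves the claim. Now sum over the blocks.

(ii) Let $k$ be the norm of $V$ relative to $(H,t')$, and let $J<\infty$ be the best constant in $\|u\|_{H,t'}\le J\|u\|_{H+V,t'}$. Part (i) with $T=T'=I$ gives $J\lesssim(1+kJ)(\log\lambda)^2$, so $J\lesssim(\log\lambda)^2$. Since $kJ\le1$, part (i) also gives the reverse inequality.
\end{proof}

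Fix a large integer $m_0$ and put $L=\theta_0^{-1/m_0}$, a small power of $\lambda$. The \emph{scales} are the numbers $t=FL^m$ with $1\le m\le3m_0$; the largest is $\lambda$. We write $X\lessapprox Y$ if $X\le C(\log\lambda)^CY$, where $C$ may depend on $m_0$. Each iteration below has $O(m_0)$ steps, so we may lose such a factor at every step. In a factor $L^C$ the exponent is always independent of $m_0$. An error is \emph{negligible} if it is $O(\lambda^{-N})$ for every $N$, and we omit such errors from the formulas.

\begin{definition}
Let $t$ be a scale, $F/t\le\phi\le1/L$, $|\xi_0|\approx\lambda$ and $v_0=v(x_0,\xi_0)$. A \emph{bump} of scale $t$, aperture $\phi$ and centre $(x_0,\xi_0)$ is an operator $r(x,D)$ whose symbol is supported in the \emph{cell}
\[
\{x_0+sv_0+y:\ |s|\lesssim1/t,\ |y|\lesssim1/\tau\}\times\{|\xi-\xi_0|\lesssim\lambda\phi\}
\]
and satisfies $|(v_0\cdot\pd_x)^k\pd_x^\beta\pd_\xi^{\beta'} r|\lesssim t^k\tau^{|\beta|}(\lambda\phi)^{-|\beta'|}$. We allow two kinds. A \emph{round} bump has $\tau=t$ and $Lt\le\lambda\phi$. A \emph{thin} bump has $\phi=F/t\ge L\theta_0$ and $\tau=t/\phi$. A \emph{family} consists of bumps of one kind, scale and aperture, with uniform constants, such that any fixed dilates of their cells have bounded overlap.
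\end{definition}

For both kinds $\tau\phi\le t$ and $L\tau\le\lambda\phi$. Each term in the expansion of the symbol of a product or an adjoint therefore gains a factor $1/L$, and the expansions hold up to negligible errors. On a cell we have $v=v_0+O(\phi)$.

We now define operators $H_t$ by downward recursion on $t$. For each scale $t<F/\theta_0$, let $V_t=\chi A[a^t,b^t]\chi$, where $c^t=(S_{\lambda F/t}-S_{\lambda F/(Lt)})c$. Then
\begin{equation}\label{sumV}
\chi(A-\bar A)\chi=\sum_{t<F/\theta_0}V_t+V_\infty ,
\end{equation}
where $V_\infty$ has the coefficients $(1-S_{\lambda/L})c$.

Choose a family of thin bumps $T_i=\zeta_i(x)\psi_i(D)$ of scale $t$ such that $\sum T_i^*T_i=I$ on the frequencies $\lambda/3\le|\xi|\le3\lambda$. To obtain it, take quadratic partitions of unity in $\xi$ at scale $\lambda\phi$, then in $x$ at scale $1/t$, and then at scale $\phi/t$ in the variables orthogonal to the velocity. Write $i\sim i'$ if fixed large dilates of the two cells meet. If $i\not\sim i'$, then $T_iV_tT_{i'}^*$ is negligible. Let $G_{ii'}$ be obtained from $T_iV_tT_{i'}^*$ by deleting all singular values greater than $L^{-2}$ relative to $(H_t,t)$. Put
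\begin{equation}\label{Ht}
V_t^\flat=\sum_{i\sim i'}T_i^*G_{ii'}T_{i'},\qquad H_t=\bar A+\sum_{t<s<F/\theta_0}V_s^\flat,\qquad \|u\|_t=\|u\|_{H_t,t},
\end{equation}
where $s$ runs over scales. These operators are self-adjoint because $G_{i'i}=G_{ii'}^*$. We delete singular values cell by cell so that $V_t^\flat$ stays local in phase space.

\begin{lem}\label{lem:bumps}
Let $t\le t'$ be scales.
\begin{enumerate}
\item[(a)] The norms $\|\cdot\|_{H_t,t'}$ and $\|\cdot\|_{t'}$ agree up to a factor $\lessapprox1$.
\item[(b)] Let $(U_j)$ be a family of bumps of scale $t$, let $\bT u=(U_ju)_j$, and let $m=O(Lt)$ be real. Then $\bT$ and $\bT^*$ have norm $\lessapprox1$ with respect to $\|\cdot\|_{H_t-m,t'}$ and its $\ell^2$ sum.
\item[(c)] Let $U$ be a round bump of scale $t$. Let $q\in\Z^d$ satisfy $|q|\lesssim t/\phi$ and $m:=p(x_0,\xi_0+q)-p(x_0,\xi_0)=O(Lt)$. Then $\|e^{iq\cdot x}Uu\|_{H_t-m,t'}\lessapprox\|u\|_{H_t,t'}$.
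\item[(d)] Let $U$ be a round bump of scale $t$ with $\phi\gtrsim\theta_0/L$ and $|p(x_0,\xi_0)|\ge L^{1/2}\lambda\phi$. Then $|p(x_0,\xi_0)|\,\|Uu\|^2\lessapprox\|Uu\|_t^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We use downward induction on $t$. By (b) at the scales $s>t$, the norm of $V_s^\flat$ relative to $(H_s,s)$ is $\lessapprox L^{-2}$. Lemma \ref{lem:transfer}(ii) gives (a). For (b) and (c) we verify the hypotheses of Lemma \ref{lem:transfer}(i). Those for $\bT^*$ follow by taking adjoints.

\emph{Step 1: $L^2$ bounds.} Regard functions on $\T^d$ as periodic, and let $k_j(x,x-y)$ be the kernel of $U_j$ on $\R^d$. For fixed $x$, the symbols $r_j(x,\cdot)$ have supports of bounded overlap. By Plancherel's theorem, the functions $z\mapsto(\lambda\phi)^{-d/2}(1+|\lambda\phi z|^2)^Nk_j(x,z)$ satisfy Bessel's inequality up to a constant. Hence
\begin{equation}\label{bessel}
\sum_j|U_jf(x)|^2\lesssim\int_{\R^d}\frac{(\lambda\phi)^d\,|f(y)|^2}{(1+\lambda\phi|x-y|)^{N}}\,dy .
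\end{equation}
This uses only $\xi$-derivatives of the symbols. It gives $\|\bT\|\lesssim1$.

\emph{Step 2: commutators with $\bar A$.} Only frequencies $O(\lambda)$ occur, and on them the first order part of $\bar A$ is $O(F)$. Taking $f(y)=(\bar c(x)-\bar c(y))u(y)$ in \eqref{bessel} gives $\|[\bar c,\bT]\|\lesssim F/(\lambda\phi)$. This contributes $O(F/\phi)=O(t)$ to $[\bar A,\bT]$. The rest of the commutator has the symbols
\[
-iv\cdot\pd_xr_j-\lambda^{-1}\bar a^{kl}\pd_k\pd_lr_j=O(t+\phi\tau+\tau^2/\lambda)=O(t).
\]
By \eqref{bessel}, $\|[\bar A,\bT]\|\lesssim t$. In the setting of (c),
\[
e^{-iq\cdot x}\bar Ae^{iq\cdot x}-\bar A-m=\frac{2\bar aq\cdot(D-\xi_0)+(\bar a(x)-\bar a(x_0))q\cdot(2\xi_0+q)+O(F|q|)}{\lambda}.
\]
Composed with $U$, this is $O(|q|\phi)=O(t)$. Thus $(\bar A-m)e^{iq\cdot x}U-e^{iq\cdot x}U\bar A=O(t)$ on $L^2$.

\emph{Step 3: commutators with $V_s^\flat$.} Let $t<s<F/\theta_0$, and let $W$ be one of the $U_j$ or $e^{iq\cdot x}U$. Let $T_i$ be a thin bump in the definition of $V_s^\flat$. Either its cell lies in a fixed dilate of the cell of $W$, or $T_iW$ and $T_iW^*$ are negligible. In the first case its velocity is $v_i=v_0+O(\phi)$. We have $|q|^2/\lambda\lesssim t^4/(\lambda F^2)\le t$, so that
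\[
|q\cdot v_i|\lesssim|m|+|q|^2/\lambda+|q|\phi\lesssim Lt .
\]
On the symbol $r$ of $W$, a derivative along $v_i$ therefore costs $Lt$, any $x$-derivative costs $t/\phi$, and a $\xi$-derivative costs $1/(\lambda\phi)$. Since $\phi\ge F/t$, each cost is at most $\eta=Lt/s\le1$ times the corresponding cost for $T_i$. Let $r(i)$ be the value of $r$ at the centre of $T_i$. The symbol expansions give
\[
T_iW=r(i)T_i+\eta T_i',\qquad T_iW^*=\overline{r(i)}\,T_i+\eta T_i'',
\]
where $T_i',T_i''$ are thin bumps with the same cell as $T_i$. Also $r(i)-r(i')=O(\eta)$ for $i\sim i'$. So the leading terms cancel in
\[
\la[V_s^\flat,W]u,u'\ra=\sum_{i\sim i'}\Big(\la G_{ii'}T_{i'}Wu,T_iu'\ra-\la G_{ii'}T_{i'}u,T_iW^*u'\ra\Big).
\]
By (b) at the scale $s$, the sum is $\lessapprox L^{-2}\eta\|u\|_s\|u'\|_s$. Each $i$ contributes for only $O(1)$ of the $U_j$, so the same bound holds for $[V_s^\flat,\bT]$. Since $|m|\lesssim s$, part (a) gives $\|u\|_s^2\lessapprox(s/t)\|u\|^2_{H_t-m,t}$, and likewise with $m=0$. As $L^{-2}\eta s/t=L^{-1}$, Steps 2 and 3 prove (b) and (c).

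\emph{Step 4.} Put $p_0=p(x_0,\xi_0)$. Write $U=\tilde UU$ with a slightly larger round bump $\tilde U$. By \eqref{bessel}, $\|(\bar A-p_0)Uu\|\lesssim\lambda\phi\|Uu\|$. Most of the spectral measure of $Uu$ thus lies where $|\bar A|\ge|p_0|/2$. With $t_0=F/\theta_0$ we have $H_{t_0}=\bar A$, so (a) gives
\[
|p_0|\|Uu\|^2\lesssim\|Uu\|^2_{\bar A,t_0}\lessapprox\|Uu\|_t^2+t_0\|Uu\|^2 .
\]
The last term can be absorbed, since $t_0=\lambda\theta_0^2\lesssim L^{-1/2}|p_0|$.
\end{proof}

An annular multiplier has the form $\bT_1^*\bT_2$ for two families of round bumps of aperture $1/L$. It therefore has norm $\lessapprox1$ with respect to $\|\cdot\|_t$ when $t\le\lambda/L^2$.

We estimate Hilbert--Schmidt norms by duality. Let $\gamma$ be an operator with kernel $\sum\hat\gamma(\xi,\xi')e^{i(\xi\cdot x-\xi'\cdot y)}$, where $|\xi|\approx|\xi'|\approx\lambda$ on the support of $\hat\gamma$. Define its density and its norms by
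\[
\rho_\gamma(x)=\gamma(x,x),\qquad \|\gamma\|_{t,t'}=\big\|\la H_t\ra_t^{1/2}\,\gamma\,\la H_{t'}\ra_{t'}^{1/2}\big\|_{\HS}.
\]
By Lemma \ref{lem:bumps}(a), for $s\ge t'$,
\begin{equation}\label{trivial}
\|\gamma\|^2_{t,t'}\lessapprox\|\gamma\|^2_{t,s}\lessapprox(s/t')\|\gamma\|^2_{t,t'} .
\end{equation}
Let $\theta_0\lesssim\theta\le1$. We say that $\gamma$ has \emph{type} $(\pm,\theta)$ if $|\xi\pm\xi'|\approx\lambda\theta$ and $|\xi\mp\xi'|\approx\lambda$ on the support of $\hat\gamma$. Put $t^*=\lambda\theta$ for the type $(-,\theta)$, and $t^*=\lambda\theta^2$ for the type $(+,\theta)$. The next lemma raises a scale without the loss in \eqref{trivial} and without changing the density.

\begin{lem}[Key lemma]\label{lem:key}
(i) If $Lt\le t'$ and $t\le\lambda/L^2$, there is $\tilde\gamma$ with $\rho_{\tilde\gamma}=\rho_\gamma$ and $\|\tilde\gamma\|_{Lt,t'}\lessapprox\|\gamma\|_{t,t'}$. Its Fourier support is within $O(Lt)$ of that of $\gamma$.

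(ii) If $\gamma$ has type $(\pm,\theta)$ and $LF/\theta\le t\le t^*/L^2$, then $\rho_\gamma=\rho_{\tilde\gamma}+\rho_{\gamma'}+\rho_{\gamma''}$ for three operators of the same type with
\[
\|\tilde\gamma\|_{Lt,t}\lessapprox\|\gamma\|_{t,t},\qquad \|\gamma'\|^2_{t,\lambda}+\|\gamma''\|^2_{\lambda,t}\lessapprox L\theta^{-1}\|\gamma\|^2_{t,t}.
\]
\end{lem}

\begin{proof}
Take $\phi=1/L$ in (i) and $\phi=\theta/L$ in (ii). Choose a partition $\sum\zeta_Q^2=1$ in $x$ at scale $1/t$, with centres $x_Q$, and a partition $\sum\psi_\omega=1$ in $\xi$, with centres $\omega\in\lambda\phi\Z^d$. The relevant operators $U_{Q\omega}=\zeta_Q\psi_\omega(D)$ form a family of round bumps. We \emph{split} $\gamma$ into the pieces $\gamma_{Q\omega\omega'}=U_{Q\omega}\gamma U_{Q\omega'}^*$, whose densities add up to $\rho_\gamma$. We have $U_{Q\omega}=\tilde U_{Q\omega}U_{Q\omega}=\tilde U_{Q\omega}^*U_{Q\omega}$ for slightly larger bumps. Applying Lemma \ref{lem:bumps}(b) on both sides of $\gamma$, we get, for every set $\mathcal S$ of triples,
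\begin{equation}\label{split}
\Big\|\sum_{\mathcal S}\gamma_{Q\omega\omega'}\Big\|^2_{t,t'}\lessapprox\sum_{\mathcal S}\|\gamma_{Q\omega\omega'}\|^2_{t,t'}\lessapprox\|\gamma\|^2_{t,t'} .
\end{equation}

Suppose that for each integer $1\le j\le L$ and each triple in $\mathcal S$ we have $q=q_j(Q,\omega,\omega')\in\Z^d$ with $|q|\lesssim t/\phi$ and
\begin{equation}\label{shift}
\begin{aligned}
p(x_Q,\omega+q)-p(x_Q,\omega)&=jt+O(t),\\
p(x_Q,\omega'+q)-p(x_Q,\omega')&=O(\min\{t',Lt\}).
\end{aligned}
\end{equation}
Suppose also that, for fixed $j$ and $Q$, every ball of radius $\lambda\phi$ contains $O(1)$ of the pairs $(\omega+q,\omega'+q)$. Put
\[
\gamma_j=\sum_{\mathcal S}e^{iq\cdot x}\gamma_{Q\omega\omega'}e^{-iq\cdot x}.
\]
Conjugation by $e^{iq\cdot x}$ does not change a density. Apply Lemma \ref{lem:bumps}(c) to each term. Then sum the terms as in \eqref{split}, using Lemma \ref{lem:bumps}(b) with $m=jt$ and bumps centred near the shifted frequencies. This gives
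\[
\big\|\la H_t-jt\ra_t^{1/2}\gamma_j\la H_{t'}\ra_{t'}^{1/2}\big\|_{\HS}\lessapprox\|\gamma\|_{t,t'} .
\]
Let $\tilde\gamma$ be the average of the $\gamma_j$. For every real number $E$,
\[
\la E\ra_{Lt}\sum_{1\le j\le L}\la E-jt\ra_t^{-1}\lesssim L\log L .
\]
The Cauchy--Schwarz inequality in the spectral representation of $H_t$ now yields $\|\tilde\gamma\|_{Lt,t'}\lessapprox\|\gamma\|_{t,t'}$. It remains to find $q$. Rounding to $\Z^d$ changes \eqref{shift} by $O(1)$, so we may look for $q\in\R^d$.

(i) Use all triples and $q=jt\,v/|v|^2$, where $v=v(x_Q,\omega)$. Then $|q|\lesssim Lt\le\lambda\phi$ and $|q|^2/\lambda\lesssim t$, so all the conditions hold.

(ii) Here $t'=t$. Let $\gamma'$ be the sum of the pieces with $|p(x_Q,\omega')|\ge L^{1/2}\lambda\phi$. Let $\gamma''$ be the sum of the other pieces with $|p(x_Q,\omega)|\ge L^{1/2}\lambda\phi$. Their bounds follow from \eqref{split} and Lemma \ref{lem:bumps}(d). Let $\mathcal S$ consist of the remaining triples.

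For a triple in $\mathcal S$, use the inner product defined by $\bar a(x_Q)$. Then $\la\omega-\omega',\omega+\omega'\ra=O(L^{-1/2}\lambda^2\theta)$, while $|\omega-\omega'||\omega+\omega'|\approx\lambda^2\theta$. Hence $|\omega\wedge\omega'|\approx\lambda^2\theta$.

For the type $(+,\theta)$, solve $2\la\omega,q\ra=\lambda jt$ and $\la\omega',q\ra=0$ in the plane of $\omega$ and $\omega'$. Then $|q|\lesssim Lt/\theta\le\lambda\phi$ and $|q|^2/\lambda\lesssim t$, so all the conditions hold.

For the type $(-,\theta)$, put $k=\omega-\omega'$. The angle between the lines spanned by $k$ and $\omega'$ is bounded below. Let $\omega'+q$ be the small rotation of $\omega'$, in the plane of $k$ and $\omega'$, for which $2\la k,q\ra=\lambda jt$. By the implicit function theorem it exists and satisfies $|q|\lesssim Lt/\theta\le\lambda/L$, and $|\pd q/\pd\omega'|\lesssim1/L$ for fixed $k$. The left sides of \eqref{shift} equal $jt$ and $0$. The shift preserves $k\in\lambda\phi\Z^d$, and for fixed $k$ the map $\omega'\mapsto\omega'+q$ shrinks distances by at most a factor $2$. This gives the overlap condition.

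In both cases $\xi\pm\xi'$ moves by $O(\lambda\theta/L)$ and $\xi\mp\xi'$ moves by $O(\lambda/L)$, so the type is preserved.
\end{proof}

\begin{prop}\label{prop:density}
Let $t$ be a scale. The following estimates hold in $L^2(\T^d)$.
\begin{enumerate}
\item[(a)] If $\lambda\theta_0\lesssim\mu\le\lambda/10$, then
\[
\|(\rho_\gamma)_\mu\|^2\lesssim L^C\frac{\lambda^{d-1}}{\mu}\Big(1+\frac{\lambda F}{\mu t}\Big)^2\|\gamma\|^2_{t,t}.
\]
\item[(b)] If $t\le F/\theta_0$, then
\[
\|(1-S_{\lambda/10})\rho_\gamma\|^2\lesssim L^CM_t\|\gamma\|^2_{t,t},\qquad M_t=\lambda^{d-2}\max_{\theta_0\le\theta\le1}\theta^{d-3}\Big(1+\frac F{\theta t}\Big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
First suppose only that $|\xi+\xi'|\lesssim\lambda\theta$ on the support of $\hat\gamma$, where $\theta_0\lesssim\theta\le1$. For $\theta=1$ this is no restriction. Each Fourier coefficient of $\rho_\gamma$ is a sum of $O((\lambda\theta)^d)$ values of $\hat\gamma$. Hence $\|\rho_\gamma\|^2\lesssim(\lambda\theta)^d(t\lambda)^{-1}\|\gamma\|^2_{t,\lambda}$. Before using this bound, apply Lemma \ref{lem:key}(i) with $t'=\lambda$ until $t>\lambda\theta/L^2$. The support condition persists, and we obtain, for every scale $t$,
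\begin{equation}\label{sup}
\|\rho_\gamma\|^2\lesssim L^C(\lambda\theta)^{d-1}\lambda^{-1}\|\gamma\|^2_{t,\lambda}.
\end{equation}

Next let $\gamma$ have type $(\pm,\theta)$ and let $t\ge LF/\theta$. Lemma \ref{lem:key}(ii), followed by Lemma \ref{lem:key}(i) for the adjoint, passes from $(t,t)$ to $(Lt,Lt)$. Repeat this until $t>t^*/L^2$, and then raise the second scale to $\lambda$ by \eqref{trivial}. Apply \eqref{sup} to the result and to the operators $\gamma'$ and $\gamma''^*$ produced on the way. For the sign $-$ we use \eqref{sup} with $\theta=1$. Since $\lambda/t^*\ge1/\theta$, we get
\begin{equation}\label{types}
\|\rho_\gamma\|^2\lesssim L^C\lambda^{d-2}\|\gamma\|^2_{t,t}\times\begin{cases}\theta^{-1}&\text{for the type }(-,\theta),\\ \theta^{d-3}&\text{for the type }(+,\theta).\end{cases}
\end{equation}

(a) Let $\theta=\mu/\lambda$. By \eqref{trivial} it suffices to treat the least scale $t\ge LF/\theta$. Split $\gamma$ with aperture $\theta/L$ and discard the pieces that do not contribute to $(\rho_\gamma)_\mu$. What remains has type $(-,\theta)$, so \eqref{split} and \eqref{types} apply.

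(b) Split $\gamma$ with aperture $F/t$ and discard the pieces with $|\omega-\omega'|\le\lambda/100$. Sort the pieces with $|\omega+\omega'|\ge\lambda LF/t$ into operators of type $(+,\theta)$, with $\theta$ dyadic, and apply \eqref{types} to these. Raise the sum of the remaining pieces from $(t,t)$ to $(t,Lt)$ by \eqref{trivial}, and then to $(Lt,Lt)$ by Lemma \ref{lem:key}(i). This multiplies its squared norm by a factor $\lessapprox L$.

Repeat the procedure up to the scale $F/\theta_0$. At the scale $s$ the accumulated loss is $\lessapprox s/t$. A piece of type $(+,\theta)$ is split off either at $s=t$ or at a scale $s\lesssim L^2F/\theta$, so it contributes at most $L^CM_t\|\gamma\|_{t,t}^2$. The last remainder has $|\xi+\xi'|\lesssim L^2\lambda\theta_0$. By \eqref{trivial} and \eqref{sup} it contributes at most $L^C(\lambda\theta_0)^{d-1}t^{-1}\|\gamma\|^2_{t,t}$. Finally $(\lambda\theta_0)^{d-1}/t\le M_t$, because $F=\lambda\theta_0^3$.
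\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HS}]
We have $\Tr(m_1fm_2\gamma)=\int f\rho_{m_2\gamma m_1}$. Let $t\le F/\theta_0$, and let $f$ have only frequencies $\gtrsim\lambda\theta_0$. By Proposition \ref{prop:density} and duality, the squared Hilbert--Schmidt norm of $m_1fm_2$ relative to $(H_t,t)$ is at most a constant times
\begin{equation}\label{dual}
L^C\sum_{\mu\le\lambda/10}\frac{\lambda^{d-1}}{\mu}\Big(1+\frac{\lambda F}{\mu t}\Big)^2\|f_\mu\|^2+L^CM_t\|(1-S_{\lambda/100})f\|^2,
\end{equation}
where the sum is dyadic. Let $t_*$ be the largest scale not exceeding $\min\{Lw,F/\theta_0\}$. Then $M_{t_*}\lesssim M_w$. Put
\[
\mathcal R=\lambda^{d-1}\max_{\lambda\theta_0\le\mu\le\lambda}\mu^{1-2\alpha}+B^2M_w .
\]

The operator $V_t$ is a sum of terms $m_1(\lambda c^t)m_2$. By \eqref{coef} and \eqref{dual}, its squared Hilbert--Schmidt norm relative to $(H_t,t)$ is $O(L^C\mathcal R)$. By Lemma \ref{lem:bumps}(b), the squared norms of the pieces $T_iV_tT_{i'}^*$ have sum $O(L^C\mathcal R)$. We deleted only singular values above $L^{-2}$, so $V_t-V_t^\flat$ has rank $O(L^C\mathcal R)$ up to a negligible error. In the same way, delete the singular values of $V_\infty$ above $L^{-2}$ relative to $(H_{t_*},t_*)$. This is a change of rank $O(L^C\mathcal R)$. Call the result $V_\infty^\flat$, and put
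\[
H=\bar A+\sum_{t<F/\theta_0}V_t^\flat+V_\infty^\flat .
\]
By \eqref{sumV}, $H$ has the stated form with $\rank K\lesssim L^C\mathcal R$. By Lemma \ref{lem:transfer}(ii), $\|u\|_{t_*}^2\lessapprox\|u\|^2_{H,t_*}\le L\|u\|^2_{H,w}$.

For $f=\pd_k(c-\bar c)$ we have $\|f\|_\infty\lesssim B$ and $\|f_\mu\|_\infty\lesssim(\mu/\lambda)\mu^{1-\alpha}$. The factor $\mu/\lambda$ cancels the bracket in \eqref{dual}, because $t_*\ge F$. So the squared Hilbert--Schmidt norm in the theorem is also $O(L^C\mathcal R)$.

It remains to estimate $\mathcal R$. Evaluating at $\theta=1$ and $\theta=\theta_0$, we find
\[
\frac{B^2M_w}{\lambda^{d-1}}\lesssim\frac{B^2}{\lambda}+\frac{B^2\theta_0^{d-3}}{\lambda}+\frac{B^2\theta_0^{d-1}}{w}\lesssim\lambda^{1-\kappa}\le\lambda^{-\epsilon}w .
\]
Here we used \eqref{kappa2} and, for $d=2$, the inequality $B/\lambda\le\theta_0^{3/2}$. The maximum of $\mu^{1-2\alpha}$ is at most $\lambda^{1-\kappa}$ if $\alpha<1/2$, and is a negative power of $\lambda$ if $\alpha>1/2$. Thus $\mathcal R\lesssim\lambda^{-2\epsilon'}w\lambda^{d-1}$ for some $\epsilon'>0$ independent of $m_0$. Choose $m_0$ so large that $L^C\le\lambda^{\epsilon'}$.
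\end{proof}

\section{Counting functions of operators with rough coefficients}\label{sec:count}

Let $\Sigma^d$ be a smooth closed manifold with a fixed finite atlas, whose charts are identified with open subsets of $\T^d$. Let $b\,dx$ be a positive density and $a^{ij}\,dx$ a symmetric tensor density on $\Sigma$. The operator $P=-b^{-1}\dv a\n$ is self-adjoint on $L^2(b\,dx)$. Let $E_j$ be its eigenvalues, and put $N_P(\lambda)=\#\{j:E_j<\lambda^2\}$.

\begin{thm}\label{thm:general}
Suppose that in each chart $a$ and $b$ are restrictions of coefficients satisfying Assumption \ref{ass}. Then
\[
N_P(\lambda)=c_d\lambda^d\int_\Sigma b^{d/2}(\det a)^{-1/2}dx+O(w\lambda^{d-1}).
\]
The implied constant depends only on $\alpha$, $\epsilon$, the atlas and the constants in Assumption \ref{ass}.
\end{thm}

The proof needs two lemmas. The first locates the frequencies of eigenfunctions. We state it for more general forms, which will occur in Section \ref{sec:domains}. Write $\|u\|^2_{H^1_\lambda}=\|u\|^2+\lambda^{-2}\|\n u\|^2$, and let $H^{-1}_\lambda$ be the dual space.

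\begin{lem}\label{lem:freq}
Let $P$ be the operator on $L^2(b\,dx)$ of the form $\int a(\n u,\n u)+\lambda m\cdot\n(u^2)$. In each chart let $|a-I|+|b-1|\le c_*$ and $|m|\lesssim\lambda^{-\alpha}$, and let $a,b$ be within $O(\lambda^{-\alpha})$ of functions with Lipschitz constant $O(B)$. Let $r\in\{1/10,2\}$, and let $\cE$ be the spectral subspace on which $|\lambda^{-2}P-1|\le r$. Let $\psi\in C_c^\infty(\R^d)$ equal $1$ where $||\xi|^2-1|\le2r$. Let $\zeta$ be supported in a chart, with $|\zeta|\lesssim1$ and $|\n\zeta|\lesssim B$. Then
\[
\|(1-\psi(D/\lambda))\zeta u\|_{H^1_\lambda}\lesssim\lambda^{-\alpha}\|u\|\qquad(u\in\cE).
\]
\end{lem}

\begin{proof}
Let $J=(1-\psi(D/\lambda))\zeta$, and let $N_0,N_1$ be its norms from $\cE$ to $L^2$ and to $H^1_\lambda$. The operator $J$ commutes with $\lambda^{-1}\n$, $a$ and $b$ up to $O(\lambda^{-\alpha})$. For a unit vector $u\in\cE$ put $u'=(\lambda^{-2}P-1)u$. Then $u'\in\cE$, $\|u'\|\le r$ and $\|u\|_{H^1_\lambda}\lesssim1$. Commuting $J$ through this equation gives
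\[
(-\lambda^{-2}\Delta-1)Ju=Ju'+O(c_*N_1+\lambda^{-\alpha})\quad\text{in }H^{-1}_\lambda(\T^d).
\]
The multiplier on the left has modulus at least $2r$ on the Fourier support of $Ju$. Hence $N_0\le N_0/2+C(c_*N_1+\lambda^{-\alpha})$ and $N_1\le C(N_0+c_*N_1+\lambda^{-\alpha})$. For small $c_*$ this gives $N_1\lesssim\lambda^{-\alpha}$.
\end{proof}

Return to the operator of Theorem \ref{thm:general}. Let $u_j$ be a real orthonormal eigenbasis, and write $Z_{jk}=\la Zu_k,u_j\ra$. Fix a smooth embedding $(X_l)$ of $\Sigma$ in a Euclidean space. Let $Y_l$ be the gradient of $X_l$ for the induced metric, so that $\sum Y_l\otimes dX_l$ is the identity. Let $\Gamma_l=b^{-1}a\,dX_l$ be its gradient for the metric of $P$. For a vector field $Y$, let $\dv_bY$ be its divergence with respect to $b\,dx$. The operator $\hat Y=Y+\frac12\dv_bY$ is antisymmetric, and
\begin{equation}\label{comm}
\sum_l[\hat Y_l,X_l]=d,\qquad [P,X_l]=-2\hat\Gamma_l .
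\end{equation}
Below, $Z$ denotes any of the operators $\hat Y_l,\hat\Gamma_l$. The coefficients of order $2-i$ of $[P,Z]$ are $O(B\lambda^i)$. The elliptic $H^2$ estimate therefore gives
\begin{equation}\label{crude}
\|[P,Z]u_j\|\lesssim B\Lambda^2\qquad\text{if }\Lambda\ge\lambda\text{ and }E_j\le4\Lambda^2 .
\end{equation}
By the min-max principle there are $O(\Lambda^d)$ such $j$. Put $e_j=(E_j-\lambda^2)/\lambda$, and let $\cE$ be the span of the $u_j$ with $|e_j|\le\lambda/10$.

\begin{lem}\label{lem:diffusion}
Let $w\le W\le\lambda$. With a constant independent of $W$,
\[
\cD(Z):=\sum_{\min\{E_j,E_k\}\le4\lambda^2}\frac{(e_j-e_k)^2Z_{jk}^2}{(W+|e_j|+|e_k|)^2}\lesssim w\lambda^{d+1}+\lambda^2\sum_{u_j\in\cE}\frac{w^2}{(W+|e_j|)^2}.
\]
\end{lem}

\begin{proof}
By \eqref{crude}, the terms in which $u_j$ or $u_k$ is not in $\cE$ contribute $O(B^2\lambda^d)=O(w\lambda^{d+1})$. If $d=1$, then $w\ge B$ and \eqref{crude} bounds the other terms too. So let $d\ge2$, and consider only $u_j,u_k\in\cE$.

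An operator of norm $O(B)$ on $\cE$ also contributes $O(B^2\lambda^d)$. By \eqref{coef} and a partition of unity, we may therefore replace $Z$ by a vector field $Y$ supported in a chart, with
\begin{equation}\label{Ybounds}
|Y|\lesssim1,\qquad|\n Y|\lesssim F,\qquad|\n^2Y|\lesssim\lambda F .
\end{equation}
Let $\mathcal L_Y$ be the Lie derivative of densities. Integration by parts gives
\begin{equation}\label{lie}
(e_k-e_j)\la Yu_j,u_k\ra=e_j\la(\dv_bY)u_j,u_k\ra-\lambda\cF(u_j,u_k),
\end{equation}
where
\[
\cF(u,u')=\int\lambda^{-2}(\mathcal L_Ya)(\n u,\n u')-(\mathcal L_Yb)uu' .
\]
The first term on the right of \eqref{lie} again contributes $O(B^2\lambda^d)$, so it remains to estimate $\cF$.

The coefficients of $\cF$ are $Y^k\pd_k(c-\bar c)+O(F)$. Move $Y^k$ onto $u$, and move a cutoff equal to $1$ near the support of $Y$ onto $u'$. Then insert $\chi$ in front of both functions, using Lemma \ref{lem:freq}. The errors are $O(F+B\lambda^{-\alpha})$. Thus on $\cE$ we have $\cF=\cF_0+\cF_1$, where $\|\cF_0\|\lesssim w$ and $\cF_1$ is a finite sum of forms
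\[
\la m_1(\pd_kc-\pd_k\bar c)m_2\,\chi\zeta u,\ \chi\zeta'u'\ra_{L^2(\T^d)} .
\]
Here $m_1,m_2$ are annular multipliers, and the functions $\zeta,\zeta'$ satisfy \eqref{Ybounds}.

Let $H$ and $K$ be given by Theorem \ref{thm:HS}, and put $\mathcal A=(P-\lambda^2)/\lambda$. For $u\in\cE$ we have $A\zeta u=\zeta b\mathcal Au+O(F\|u\|)$. Also $\|[\bar A,\chi]\|\lesssim F$, and Lemma \ref{lem:freq} gives
\[
\|\chi(A-\bar A)(1-\chi^2)\zeta u\|\lesssim B\|(1-\chi^2)\zeta u\|_{H^1_\lambda}\lesssim w\|u\|.
\]
Therefore
\[
H\chi\zeta u=\chi\zeta b\,\mathcal Au+K\chi\zeta u+O(w\|u\|).
\]
By Lemma \ref{lem:transfer}(i), $\|\chi\zeta u\|^2_{H,w}\lessapprox s\|u\|^2$ for every $u\in\cE$ in the block $s$ of $(\mathcal A,w)$ with $K\chi\zeta u=0$.

Put $r=\lambda^{-\epsilon'}w\lambda^{d-1}$, and let a superscript $ss'$ denote restriction to a pair of blocks. By Theorem \ref{thm:HS}, $\cF_1^{ss'}$ is the sum of a form of rank $O(r)$ and a form with squared Hilbert--Schmidt norm $\lessapprox ss'r$. By \eqref{lie}, $\|\cF^{ss'}\|\lesssim s+s'$. If $G=G_1+G_2$, then $\|G\|^2_\HS\le\|G_1\|_\HS^2+\|G\|^2\rank G_2$. Hence
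\[
\|\cF^{ss'}\|^2_\HS\lesssim\|\cF_0^{ss'}\|^2_\HS+(\log\lambda)^C(s+s')^2r .
\]
Divide by $(W+s+s')^2$ and sum over the blocks. The first term gives $O(w^2\sum(W+|e_j|)^{-2})$, and the second gives $O(w\lambda^{d-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
\emph{Step 1: a trace identity.} Let $\Lambda\ge\lambda$. Let $f$ be continuous and piecewise smooth on $[0,\infty)$, with support in $[0,4\Lambda^2]$. Write $f_j'$ for its right derivative at $E_j$. Put $f_{jk}=(f(E_j)-f(E_k))/(E_j-E_k)$, with $f_{jk}=f_j'$ when $E_j=E_k$. Suppose that there are numbers $\omega_{jk}$ with
\[
|f'|\lesssim\Lambda^{-2},\qquad|f'_j-f'_k|\lesssim\Lambda^{-2}\omega_{jk},\qquad|2f_{jk}-f_j'-f_k'|\lesssim\Lambda^{-2}\omega_{jk}^2 .
\]
We claim that
\begin{equation}\label{sumrule}
\Big|\sum_j\big(d\,f(E_j)+2E_jf_j'\big)\Big|\lesssim B^2\Lambda^{d-2}+\Lambda^{-2}\sum_Z\ \sum_{\min\{E_j,E_k\}\le4\Lambda^2}\omega_{jk}^2Z_{jk}^2 .
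\end{equation}
We omit the summation index $l$. By \eqref{comm}, $d=2\sum_k\hat Y_{jk}X_{jk}$ and $(E_j-E_k)X_{jk}=-2\hat\Gamma_{jk}$. Hence $d\sum f(E_j)=-2\sum\hat Y_{jk}\hat\Gamma_{jk}f_{jk}$, that is,
\[
\sum_j\big(d\,f(E_j)+2f_j'\la\hat Yu_j,\hat\Gamma u_j\ra\big)=-\sum_{j,k}\hat Y_{jk}\hat\Gamma_{jk}(2f_{jk}-f_j'-f_k').
\]
The right side obeys the bound in \eqref{sumrule}. On the left we have $\sum_l\la Y_lu_j,\Gamma_lu_j\ra=E_j$. The divergences are $O(B)$, and every vector field is a combination of the $Y_l$. So there are real functions $h_l=O(B)$, independent of $j$, with
\[
\la\hat Yu_j,\hat\Gamma u_j\ra=E_j+\la hu_j,\hat Yu_j\ra+O(B^2).
\]
Since $h$ is symmetric and $\hat Y$ is antisymmetric,
\[
\sum_jf_j'\la hu_j,\hat Yu_j\ra=\tfrac12\sum_{j,k}(f_j'-f_k')h_{kj}\hat Y_{kj}.
\]
The sum of $h_{kj}^2$ over the relevant pairs is $O(B^2\Lambda^d)$. The Cauchy--Schwarz inequality proves \eqref{sumrule}.

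\emph{Step 2: eigenvalues near $\lambda^2$.} Let $\eta\ge0$ be smooth, equal to $1$ on $[0,2]$ and supported in $[0,4]$. With $e=(E-\lambda^2)/\lambda$, define $f$ by
\[
f'(E)=-\frac{\eta(E/\lambda^2)}{\lambda^2(1+e^2/W^2)},\qquad f(\infty)=0 .
\]
Then $|f|\lesssim W/\lambda$ and $|\pd_e^i(\lambda^2f')|\lesssim(W+|e|)^{-i}$. By Taylor's formula we may take $\Lambda=\lambda$ and $\omega_{jk}=|e_j-e_k|/(W+|e_j|+|e_k|)$. Put $\mathcal N=\sum_{u_j\in\cE}(1+e_j^2/W^2)^{-1}$. Then \eqref{sumrule} and Lemma \ref{lem:diffusion} give
\[
\mathcal N\lesssim W\lambda^{d-1}+(w/W)^2\mathcal N .
\]
Fix $W$ to be a large constant multiple of $w$. We obtain
\begin{equation}\label{cluster}
\#\{j:|e_j|\le W\}\lesssim \mathcal N\lesssim w\lambda^{d-1},\qquad\cD(Z)\lesssim w\lambda^{d+1}.
\end{equation}

\emph{Step 3: the counting function.} Now let $\eta$ be smooth, equal to $1$ near $0$ and supported in $[0,2]$, with $\int\eta(s)s^{d/2-1}ds=2/d$. Let $g$ be a function supported in $[0,4\Lambda^2]$ with $\int g(s)s^{d/2-1}ds=0$. Then
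\[
f(E)=\tfrac12E^{-d/2}\int_0^Eg(s)s^{d/2-1}ds
\]
is supported in $[0,4\Lambda^2]$ and solves $d\,f+2Ef'=g$.

First take $\Lambda=\lambda$ and $g(E)=1_{[0,\lambda^2)}(E)-\eta(E/\lambda^2)$. Then $f'$ is smooth at the scale $\lambda^2$, apart from one jump at $\lambda^2$. We may take $\omega_{jk}=1$ if exactly one of $e_j,e_k$ is negative, and $\omega_{jk}=\min\{1,|e_j-e_k|/\lambda\}$ otherwise. The last sum in \eqref{sumrule} is then $O(\cD(Z)+\lambda^2\#\{j:|e_j|\le W\})$. By \eqref{cluster},
\[
N_P(\lambda)=\sum_j\eta(E_j/\lambda^2)+O(w\lambda^{d-1}).
\]

Next take $g(E)=\eta(E/\Lambda^2)-2^{-d/2}\eta(E/(2\Lambda^2))$ and $\omega_{jk}=|E_j-E_k|/\Lambda^2$. By \eqref{crude} and \eqref{sumrule}, the quantity $\Lambda^{-d}\sum\eta(E_j/\Lambda^2)$ changes by $O(B^2\Lambda^{-2})$ when $\Lambda^2$ is doubled. As $\Lambda\to\infty$ it tends to $c_d\int b^{d/2}(\det a)^{-1/2}dx$, by the classical Weyl law for the fixed smooth operator $P$. Summing over $\Lambda^2=2^i\lambda^2$ gives a total change $O(B^2/\lambda^2)=O(w/\lambda)$, which finishes the proof.
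\end{proof}

\section{The counting function on $C^{1,\alpha}$ domains in Riemannian manifolds}\label{sec:domains}

\subsection{A collar of the boundary and the effective form}
Frequency estimates on a manifold refer to components in a chart, multiplied by a smooth cutoff. For $\alpha\ne1/2$, the H\"older space $C^{2\alpha}$ consists of the bounded functions with $\|f_\mu\|_\infty\lesssim\mu^{-2\alpha}$.

\begin{lem}\label{lem:collar}
Let $\Omega$ be a bounded $C^{1,\alpha}$ domain, $\alpha\ne1/2$. There are a smooth closed manifold $\Sigma$ and a $C^1$ diffeomorphism from $\Sigma\times[0,\delta]$ onto a collar of $\pd\Omega$ in $\overline\Omega$, in which the metric is
\begin{equation}\label{metric}
dt^2+g-2t\,\II_t+2m_t\,dt+O(t^{2\alpha}).
\end{equation}
Here $g$ is a $C^{2\alpha}$ metric, $\II_t$ is a symmetric tensor and $m_t$ is a one-form on $\Sigma$, with
\[
|m_t|\lesssim t^\alpha,\qquad|\II_t|\lesssim t^{\alpha-1},\qquad\|(\II_t)_\mu\|_\infty\lesssim\mu^{1-\alpha}+t^{2\alpha-1}.
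\]
Moreover there are smooth metrics $g_t$, bounded in $C^{2\alpha}$, with $|g-g_t|\lesssim t^{2\alpha}$ and $|\pd^\beta g_t|\lesssim t^{\alpha-|\beta|}$ for $|\beta|\ge1$.
\end{lem}

\begin{proof}
Let $\Phi$ be a $C^{1,\alpha}$ defining function for $\Omega=\{\Phi<0\}$. Mollify it at the scale $t$, using a partition of unity and an even kernel. The result $\Phi_t$ satisfies $|\pd_t^i\n^k\Phi_t|\lesssim t^{1+\alpha-i-k}$ if $i\ge1$ or $k\ge2$. For small $t$, the smooth hypersurfaces $\{\Phi_t=0\}$ move with the normal velocity field $-\pd_t\Phi_t\n\Phi_t/|\n\Phi_t|^2$, whose $k$th derivatives are $O(t^{\alpha-k})$.

Let $\Sigma$ be one of these hypersurfaces, and let $X_t:\Sigma\to\{\Phi_t=0\}$ be the flow. Write $\pd_tX_t=f_t\nu_t$, with $\nu_t$ the outward normal. Since $t^{\alpha-1}$ is integrable, $X_t$ converges in $C^1$ to a diffeomorphism onto $\pd\Omega$. The differentiated flow equation gives $|\pd^\beta X_t|\lesssim t^{1+\alpha-|\beta|}$ for $|\beta|\ge2$.

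Let $g_t$ and $\II_t$ be the fundamental forms of $X_t$, and let $g=\lim_{t\to0} g_t$. Because the motion is normal, $\pd_tg_t=2f_t\II_t$. Hence $|\pd^\beta\pd_tg_t|\lesssim t^{2\alpha-1-|\beta|}$, and $\|(\pd_tg_t)_\mu\|_\infty\lesssim t^{2\alpha-1}\min\{1,(\mu t)^{-2}\}$. Integration in $t$ gives all the claims about $g$ and $g_t$.

Embed a neighbourhood of $\overline\Omega$ isometrically in a Euclidean space, so that $(\II_t)_{ij}=\la\pd_iX_t,\pd_j\nu_t\ra$. Then
\[
(\II_t-\II_{2t})_{ij}=\pd_j\la\pd_iX_t,\nu_t-\nu_{2t}\ra-\la\pd_j\pd_iX_t,\nu_t-\nu_{2t}\ra+\la\pd_iX_t-\pd_iX_{2t},\pd_j\nu_{2t}\ra .
\]
This is the derivative of a function of size $O(t^\alpha)$, plus $O(t^{2\alpha-1})$. Summing dyadically from $t$ up to $\min\{\delta,1/\mu\}$ gives the bound for $(\II_t)_\mu$. For $t\ge1/\mu$ that bound is trivial.

Finally put $\varrho=t+\int_0^tf_s\,ds$ and $\Psi(x,t)=\exp_{X_t(x)}(-\varrho\,\nu_t(x))$. Up to parallel transport and errors $O(t^2)$,
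\[
\pd_t\Psi=-\nu_t-\varrho\,\n_t\nu_t,\qquad\pd_i\Psi=\pd_iX_t-\varrho\,\n_i\nu_t-(\pd_i\varrho)\nu_t .
\]
The covariant derivatives of $\nu_t$ are tangential and $O(t^{\alpha-1})$. Also $\varrho-t=O(t^{1+\alpha})$ and $\pd_i\varrho=O(t^\alpha)$. So $\Psi$ is a $C^1$ collar for small $\delta$, and taking inner products gives \eqref{metric}.
\end{proof}

Let $\ind$ denote the number of negative eigenvalues of a quadratic form. Then $N(\sigma)$ is the index of $\int_\Omega|\n u|^2-\sigma\int_{\pd\Omega}u^2$. Let $S$ be the same form with $\Omega$ replaced by a collar. Put $h=1/\sigma$ and $e(t)=\sqrt{2\sigma}\,e^{-\sigma t}$.

\begin{lem}\label{lem:reduction}
Suppose that in a collar $\Sigma\times[0,\delta]$, with $\delta$ small, the metric is $dt^2+g+O((t+h)^\alpha)$ and the boundary measure is $(1+O(h^{2\alpha}))dv_g$. Put $q_\pm(\varphi)=S(e\varphi)\pm C\sigma^{2-2\alpha}\|\varphi\|^2_{H^1_\sigma}$ for $\varphi\in H^1(\Sigma)$. If $C$ and $\sigma$ are large, then
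\[
\ind q_+\le N(\sigma)\le\ind q_- .
\]
\end{lem}

\begin{proof}
For the first inequality, cut off $e\varphi$ near $t=\delta$ and use it as a trial function. The error is exponentially small.

For the second, write $u=e\varphi+z$ on the collar, with $\int_0^\delta ez\,dt=0$ for each $x$. Integrating this condition by parts and using the Cauchy--Schwarz inequality, we get
\[
z(x,0)^2\le\frac{1+o(1)}{2\sigma}\int_0^\delta z_t^2\,dt .
\]
Hence $S(z)\ge\frac14\|\n z\|^2$. For the product metric, the mixed term $S(e\varphi,z)$ equals $e'(\delta)\int\varphi\,z(\cdot,\delta)\,dv_g$, which is exponentially small. For the actual metric it is therefore $O(\sigma^{1-\alpha}\|\varphi\|_{H^1_\sigma}\|\n z\|)$. Thus $S(u)\ge q_-(\varphi)$. The Dirichlet energy outside the collar is nonnegative, so $N(\sigma)\le\ind q_-$.
\end{proof}

\subsection{The remainder estimate: proof of Theorem \ref{thm:main}}

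\begin{proof}
Since $\kappa$ is continuous in $\alpha$, we may assume that $\alpha\ne1/2$. Use the collar of Lemma \ref{lem:collar}, and put $\mathcal K=\int_0^\delta e^2\,t\,\II_t\,dt$. Then
\[
|\mathcal K|\lesssim h^\alpha,\qquad\|\mathcal K_\mu\|_\infty\lesssim h\mu^{1-\alpha}+h^{2\alpha}.
\]
Expanding to first order in \eqref{metric}, we find
\[
S(e\varphi)=\int_\Sigma\big(a'(\n\varphi,\n\varphi)+\sigma m'\cdot\n(\varphi^2)-\sigma^2b'\varphi^2\big)dx+O(\sigma^{2-2\alpha}\|\varphi\|^2_{H^1_\sigma}),
\]
where $m'=O(h^\alpha)$ and
\[
a'=\sqrt g\,\big((1-\tr_g\mathcal K)g^{-1}+2g^{-1}\mathcal Kg^{-1}\big),\qquad b'=\sqrt g\,(1+\tr_g\mathcal K).
\]
Let $P'$ be the corresponding operator on $L^2(b'dx)$, as in Lemma \ref{lem:freq}. By Lemma \ref{lem:reduction}, $N(\sigma)$ lies between the two numbers $N_{P'}(\sigma\pm C\sigma^{1-2\alpha})$. Fix an atlas in which $g$ is close to the identity.

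We now smooth the coefficients. In the terms $\sqrt g\,g^{-1}$ and $\sqrt g$, replace $g$ by $g_h$; this changes them by $O(h^{2\alpha})$. Split $m'$ and the terms containing $\mathcal K$ by a partition of unity. Replace each resulting component $c$ by $\zeta^2S_{C\sigma}c$, where $C$ is large and $\zeta$ is a cutoff in the chart, equal to $1$ near the support of $c$. Integrate the smoothed mixed term by parts, so that it adds $h\dv m$ to the weight. Call the resulting operator $P=-b^{-1}\dv a\n$.

The change in $c$ is $\zeta^2(1-S_{C\sigma})c$. The function $(1-S_{C\sigma})c$ is $O(h^\alpha)$, and it is orthogonal to the product of two functions with frequencies at most $3\sigma$. Apply Lemma \ref{lem:freq} with $r=2$. It shows that the forms before and after smoothing differ by $O(\sigma^{2-2\alpha}\|\varphi\|^2)$ on the spectral subspace below $3\sigma^2$ of either $P$ or $P'$. By the min-max principle,
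\begin{equation}\label{sandwich}
N_P(\sigma-C\sigma^{1-2\alpha})\le N(\sigma)\le N_P(\sigma+C\sigma^{1-2\alpha}).
\end{equation}

We check Assumption \ref{ass} for $\lambda\approx\sigma$. The derivative bounds are clear, and they imply the frequency bound for $\mu\ge\sigma$. For $\mu\le\sigma$ we have $\|(h\dv m)_\mu\|_\infty\lesssim\mu h^{1+\alpha}\le h\mu^{1-\alpha}$. If $\psi$ is bounded in $C^{2\alpha}$, splitting it at the frequency $\mu/100$ gives
\[
\|(\psi\mathcal K)_\mu\|_\infty\lesssim h\mu^{1-\alpha}+h^{2\alpha}+\mu^{-2\alpha}h^\alpha\lesssim h\mu^{1-\alpha}+\mu^{-2\alpha}.
\]
The frequency bound describes a sum of two H\"older--Zygmund spaces, so it is preserved by smooth cutoffs and changes of chart. Thus Theorem \ref{thm:general} applies.

It remains to compute the volume term. For $\psi$ as above,
\[
\Big|\int\psi\mathcal K\,dx\Big|\lesssim\sum_{\mu\ \mathrm{dyadic}}\mu^{-2\alpha}\min\{h^\alpha,\ h\mu^{1-\alpha}+h^{2\alpha}\}\lesssim h+h^{2\alpha}.
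\]
Expand $b^{d/2}(\det a)^{-1/2}$ around $\sqrt{g_h}$. The quadratic terms are $O(h^{2\alpha})$. The term $\frac d2h\dv m$ integrates to zero. After $S_{C\sigma}$ is moved onto the other factor, the remaining linear terms have the form just estimated. Therefore
\[
\int_\Sigma b^{d/2}(\det a)^{-1/2}dx=\Vol(\pd\Omega)+O(h+h^{2\alpha}).
\]
Since $\kappa\le2\alpha$, the theorem follows from \eqref{sandwich} and Theorem \ref{thm:general}.
\end{proof}

\section{Euclidean domains with a large remainder}\label{sec:examples}

Let $\Omega\subset\R^n$ be a smooth bounded domain which coincides with $\{x_n>0\}$ near a ball $U\subset\{x_n=0\}$. For small $\eta\in C_c^\infty(U)$, let $\Omega_\eta$ be obtained by replacing $U$ with the graph of $\eta$. Write $N_\eta$ and $R_\eta$ for its counting function and its remainder.

We use two familiar mechanisms. Wrinkles much finer than the wavelength act as a boundary weight, as in \cite{BN}. Oscillations at half the wavelength cause Bragg reflection.

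\begin{lem}\label{lem:example}
Let $\epsilon>0$ be small. In each of the following cases, and for every large $\sigma$, there are $\eta$ and $\sigma'\in[\sigma/2,2\sigma]$ such that $\|\eta\|_{C^{1,\alpha}}\to0$ as $\sigma\to\infty$ and the stated bound holds.
\begin{enumerate}
\item[(i)] If $n\ge3$ and $\alpha<1/2$, then $R_\eta(\sigma')>\sigma^{d-2\alpha-5\epsilon}$.
\item[(ii)] If $n\in\{2,3\}$ and $\kappa^*<1$, then $|R_\eta(\sigma')|>\sigma^{d-\kappa^*-5\epsilon}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a nonzero real $\zeta\in C_c^\infty(U)$.

(i) Let $\ell=\sigma^{-1-\epsilon}$, $s=\ell^{\alpha+\epsilon}$ and $\eta=s\ell\zeta\cos(x_1/\ell)$. Then $\|\eta\|_{C^{1,\alpha}}\lesssim\ell^\epsilon$ and $s^2\sigma\to\infty$. With $\beta=1+s^2\zeta^2/4$,
\[
\sqrt{1+|\n\eta|^2}=\beta-\tfrac14s^2\zeta^2\cos(2x_1/\ell)+o(s^2).
\]
Consider the weighted problem $\pd_\nu u=\sigma\beta u$ for harmonic functions on $\Omega$. Let $\cE$ be the span of its eigenfunctions with eigenvalue below $\sigma$. The weights lie in a compact smooth family, so H\"ormander's theorem \cite{Ho} gives
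\[
\dim\cE=c_d\sigma^d\int_{\pd\Omega}\beta^d+O(\sigma^{d-1})
\]
with a uniform constant.

Let $u\in\cE$ have norm $1$ on $\pd\Omega$, and extend it to $\R^n$ by a fixed Sobolev extension operator. By elliptic regularity and the trace inequality, its $k$th derivatives are $O(\sigma^k)$ in $L^2(U\times\{x_n\})$ for $|x_n|\le1/\sigma$. Expand the Dirichlet energy and the boundary integral on $\Omega_\eta$ in powers of $\eta$. The terms linear in $\eta$, and the term with $\cos(2x_1/\ell)$, oscillate at a frequency $\gtrsim\sigma^{1+\epsilon}$. They are negligible after integration by parts. The quadratic terms have relative size $O(s^2\ell^2\sigma^2)=o(s^2)$. So the Rayleigh quotient on $\Omega_\eta$ is below some $\sigma'=\sigma(1+o(s^2))$ on all of $\cE$. Since $\Vol(\pd\Omega_\eta)=\int\beta+o(s^2)$ and $d\ge2$,
\[
R_\eta(\sigma')\ge c_d\sigma^d\int_{\pd\Omega}(\beta^d-\beta)-o(s^2\sigma^d)\gtrsim s^2\sigma^d\ge\sigma^{d-2\alpha-4\epsilon}.
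\]

(ii) Here $d\in\{1,2\}$. Put $W=\sigma^{1-\kappa^*}$ and $s=W\sigma^{-\epsilon}$. If $d=1$, let $\mathcal S=\{2\sigma\}$. If $d=2$, let $\mathcal S$ be a maximal $(W\sigma)^{1/2}$-separated subset of a quarter of the circle $|k|=2\sigma$. Then $\#\mathcal S\approx(\sigma/W)^{(d-1)/2}$ and $s\sqrt{\#\mathcal S}\approx\sigma^{1-\alpha-\epsilon}$. Define
\[
\eta=s\sigma^{-2}\zeta(x)\sum_{k\in\mathcal S}\pm\cos(k\cdot x),\qquad V=-\sigma\Delta\eta .
\]
Choose the signs at random, and apply Hoeffding's inequality on a grid of mesh $\sigma^{-3}$. For some choice of signs we get $|\n^j\eta|\lesssim\sigma^{j-1-\alpha-\epsilon}\sqrt{\log\sigma}$ for $j\le2$. In particular $\|\eta\|_{C^{1,\alpha}}\to0$.

Let $P_0=-\Delta_{\pd\Omega}$ and $P_1=P_0+V$. Apply Lemma \ref{lem:reduction} in the normal collar of $\Omega$, shifted over $U$ by $x_n=t+\eta(x)$. The only first order term in $\eta$ is $\sigma\int\n\eta\cdot\n(\varphi^2)=\int V\varphi^2$. So for $|\sigma'-\sigma|\le2W\sigma^\epsilon$, the number $N_\eta(\sigma')$ lies between the two numbers $N_{P_1}(\sigma'\pm C(1+\sigma^{1-2\alpha}+W\sigma^{\epsilon-\alpha}))$.

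Suppose that the conclusion is false. Together with H\"ormander's theorem for $P_0$, this gives $|N_{P_1}-N_{P_0}|\lesssim W\sigma^{d-1-5\epsilon}$ on the interval $|\sigma'-\sigma|\le W\sigma^\epsilon$. Put $z=\sigma^2+iW\sigma$, and fix an integer $p$ so large that the rest of the spectrum can be ignored in the next trace. Integration by parts gives
\begin{equation}\label{tau}
\Theta:=\Tr\big((P_1-z)^{-p}-(P_0-z)^{-p}\big)=O\big((W\sigma)^{-p}W\sigma^{d-1-5\epsilon}\big).
\end{equation}

We now compute $\Theta$ directly. Since $\operatorname{Im}\sqrt z\approx W$ is a positive power of $\sigma$, the resolvents are negligible between sets at a fixed distance. We may therefore replace $\pd\Omega$ by $\R^d$. Let $G=(-\Delta-z)^{-1}$ and $J=|G|^{1/2}V|G|^{1/2}$.

The Fourier transform of $V$ is $O(s\sigma)$ and decays rapidly away from $\pm\mathcal S$, and $\|V\|_{2}^2\approx s^2\sigma^2\#\mathcal S$. For any $\xi$ and $r\ge W$, at most $O(\sqrt{r/W})$ points $k\in\pm\mathcal S$ satisfy $||\xi+k|-\sigma|\le r$. Schur's test with the weight $||\xi|^2-z|^{-1/2}$ gives
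\[
\|J\|\lesssim\sup_\xi\sum_{k\in\pm\mathcal S}\frac{s\sigma}{||\xi+k|^2-z|}\lesssim\frac sW=\sigma^{-\epsilon}.
\]
Only frequencies $k$ with $||k|-2\sigma|\le\sqrt W$ matter in $V$. For these, the substitution $\xi=y-k/2$ and integration first along $k$ give
\[
\int\frac{d\xi}{||\xi|^2-z|\,||\xi+k|^2-z|}\lesssim\sigma^{-1}(W\sigma)^{(d-3)/2}\log\sigma .
\]
Hence $\|J\|^2_\HS\lesssim\mathcal M\log\sigma$, where
\[
\mathcal M=\|V\|_2^2\,\sigma^{-1}(W\sigma)^{(d-3)/2}\approx W\sigma^{d-1-2\epsilon}.
\]
Both bounds persist when $z$ moves by $W\sigma/2$. Since $\int V=0$, the Neumann series gives
\[
(p-1)!\,\Theta=\sum_{m\ge2}\frac{(-1)^m}{m}\,\pd_z^p\Tr(VG)^m .
\]
We have $|\Tr(VG)^m|\le\|J\|^{m-2}\|J\|_\HS^2$. By Cauchy's estimate, the terms with $m\ge3$ sum to $o(\mathcal M(W\sigma)^{-p})$.

For $m=2$ we use the standard formula
\[
\Tr(VG)^2=C_d\int|\hat V(k)|^2\int_{-1/2}^{1/2}\Big(\frac{|k|^2}4-z-|k|^2y^2\Big)^{d/2-2}dy\,dk,\qquad C_d>0 .
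\]
For the relevant $k$ we have $|k|^2/4-z=-iW\sigma(1+o(1))$. Differentiate $p$ times in $z$ and rescale $y$. The inner integral becomes $\sigma^{-1}(W\sigma)^{(d-3)/2-p}$ times a factor which tends to a nonzero multiple of the Beta integral $\int_\R(i+y^2)^{d/2-2-p}dy\ne0$. Therefore $|\Theta|\approx\mathcal M(W\sigma)^{-p}$, which contradicts \eqref{tau}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Start with a smooth domain whose boundary contains flat balls $U_1,U_2,\dots$ with disjoint closures. At the $j$th step, apply Lemma \ref{lem:example} on $U_j$ to the smooth domain constructed so far, with $\epsilon=\epsilon_j\to0$ and $\sigma\ge j$. Use part (ii) if $n\le3$ and part (i) if $n\ge4$. Since $N$ is left continuous, we may assume that the resulting $\sigma'$ is not an eigenvalue.

By the min-max principle, each Steklov eigenvalue is continuous under $C^1$ perturbations of the boundary. So is the boundary volume. Taking the later values of $\sigma$ large enough, we can therefore keep the $j$th inequality and make the perturbations summable in $C^{1,\alpha}$. The limit domain satisfies the first assertion.

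If $n\ge3$ and $\alpha<1/2$, use part (i) at every step. Then $\limsup R(\sigma)/\sigma^{n-2}=+\infty$, so \eqref{polya} fails for every $C$.
\end{proof}

\end{document}
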